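\documentclass[letterpaper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bmc}{{BM$st$C}}
\newcommand{\dks}{{D$k$S}}
\newcommand{\nfi}{{NFI}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\st}{$s$-$t$}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Near-Optimal Hardness for Network Flow Interdiction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Network Flow Interdiction asks which edges of a network should be deleted, within a budget, to make the maximum \st-flow as small as possible.
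Chestnut and Zenklusen gave a $2(n-1)$-approximation algorithm for $n$-vertex graphs, and a reduction from Densest $k$-Subgraph as evidence of hardness.
We prove that, for every $\epsilon>0$, it is NP-hard to approximate the problem within a factor of $n^{1-\epsilon}$.
The exponent in their approximation ratio is therefore optimal unless P${}={}$NP.
The reduction is deterministic, and the bound holds for unit costs, for simple bipartite graphs, and with $n$ replaced by the total number of vertices and edges.
We obtain the same hardness factor $n^{1-\epsilon}$ for Budgeted Minimum \st-Cut, $k$-Route \st-Cut, and Minimum-Size Bounded-Capacity Cut.
\end{abstract}

\smallskip
\noindent {\small {\bf Keywords:} Network flow interdiction, hardness of approximation, $k$-route cuts, lossless condensers}

\section{Introduction}

Consider an undirected graph $G=(V,E)$ with a source $s$ and a sink $t$, in which each edge $e$ has a capacity $u(e)$ and a removal cost $c(e)$.
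In the \emph{Network Flow Interdiction (\nfi{})} problem we may delete edges of total cost at most $B$, and we want the maximum \st-flow in the remaining graph to be as small as possible.
Throughout, $n=|V|$ and $m=|E|$.

Phillips~\cite{phillips} and Wood~\cite{wood} proved that \nfi{} is strongly NP-hard.
Good solutions can be found if the budget may be exceeded~\cite{burch}.
When it may not, the best known ratio is $2(n-1)$, due to Chestnut and Zenklusen~\cite{cz}.
For unit costs there is also a $(B+1)$-approximation, due to Boeckmann and Thielen~\cite{bt}.

The known lower bounds come from dense subgraph problems.
Chestnut and Zenklusen~\cite{cz} turn an $\alpha(n)$-approximation for \nfi{} into a $2\alpha(n^2)^2$-approximation for Densest $k$-Subgraph (\dks{}).
Guruganesh, Sanit\`a, and Swamy~\cite{gss}, building on Chuzhoy et al.~\cite{cmvz}, reduce the hypergraph version of \dks{} to $k$-Route \st-Cut, which is equivalent to \nfi{} with unit costs~\cite{ls}.
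These reductions give a hardness factor of $n^{1/(\log\log n)^{O(1)}}$ under the Exponential Time Hypothesis, by a theorem of Manurangsi~\cite{manurangsi}, and a polynomial factor with a small exponent under average-case conjectures~\cite{gss,cdm}.
For \dks{} itself, NP-hardness of approximation has been announced only very recently, and only with a constant factor (see~\cite{rashkovits} and its references).
Moreover, \dks{} has an $O(n^{1/4+\epsilon})$-approximation~\cite{bhaskara}, so no future lower bound for \dks{} can make the reduction of~\cite{cz} match the ratio $2(n-1)$.

We determine the correct exponent.
\emph{For every $\epsilon>0$, it is NP-hard to approximate \nfi{} within a factor of $(n+m)^{1-\epsilon}$, even with unit costs} (Theorem~\ref{thm: hardness}).
Thus, unless P${}={}$NP, the ratio $2(n-1)$ cannot be improved to $n^{1-\epsilon}$, and the ratio $B+1$ cannot be improved to $(B+1)^{1-\epsilon}$.
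The only hardness result that we use is the constant gap for Max-Cut that follows from the PCP theorem.

Our reduction builds a network in which an \st-cut chooses a list of labels at each of a number of nodes.
If the Max-Cut instance has a good solution, then one label per node is enough to meet the budget.
Otherwise, some node needs more than $L$ labels, where $L$ is a polynomial of our choice.
The difficulty is to achieve this with only $L^{1+\epsilon}$ possible labels per node and only $L^{\epsilon}$ nodes.
We first solve the problem with long labels, and then we repeatedly replace the labels by shorter hash values.
The hash functions are nearly injective on every short list, and this lets a cut function check that lists are consistent by comparing their sizes.

Several ingredients have earlier sources.
The hash functions are variants of the lossless condensers of Guruswami, Umans, and Vadhan~\cite{guv}, whose linearity over $\F_2$ was noted by Cheraghchi~\cite{cheraghchi}.
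Maps that are injective on short lists have been used in hardness proofs before, for example in Khot's smooth Label Cover~\cite{khot} and in work of Marx~\cite{marx} on monotone circuits.
The repeated shortening of labels is modeled on proof composition~\cite{as}, the gadgets that treat one coordinate at a time resemble the sum-check protocol~\cite{lfkn}, and Lemma~\ref{lem: decoding} is in the spirit of stability results for near-coverings~\cite{dm}.

Section~\ref{sec: preliminaries} fixes notation and defines the intermediate problem on lists.
Section~\ref{sec: lossless} constructs the hash functions.
We encode Max-Cut with long labels in Section~\ref{sec: maxcut}, shorten the labels in Section~\ref{sec: shortening}, and complete the reduction in Section~\ref{sec: hardness}.
Section~\ref{sec: variants} treats related problems.

\section{Preliminaries}\label{sec: preliminaries}

Costs, capacities, and budgets are nonnegative integers.
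We write $\delta(U)$ for the set of edges with exactly one endpoint in $U$.
By the max-flow/min-cut theorem, the optimal value of an \nfi{} instance is
\begin{equation}\label{eq: opt}
\OPT=\min\{u(\delta(U)\setminus R)\mid s\in U\subseteq V\setminus\{t\},\ R\subseteq E,\ c(R)\leq B\}.
\end{equation}
Logarithms are to base 2.
An expectation $\E_\tau$ is over a uniformly random element $\tau$ of a finite set, and $[P]$ is 1 if the statement $P$ holds and 0 otherwise.
All vector spaces are finite and of characteristic two.
Linearity and dimension refer to $\F_2$ unless another field is named, and linear and affine maps are given by matrices.
The parameter $L\geq 2$ is an integer, and $\eta\in(0,\frac12]$ is rational.

We reduce from the following form of Max-Cut.

\begin{fact}[\cite{py,as,almss}]\label{fact: maxcut}
There are rational constants $0<\alpha<\beta<1$ for which it is NP-hard to distinguish the following two kinds of simple graphs $H$.
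In a \emph{yes-instance}, some 2-coloring of the vertices leaves at most an $\alpha$ fraction of the edges monochromatic.
In a \emph{no-instance}, every 2-coloring leaves at least a $\beta$ fraction monochromatic.
\end{fact}

We put $\gamma=(\beta-\alpha)/2$ and $N=|V(H)|$.
By adding isolated vertices we may assume that $N$ exceeds any given constant.

A \emph{system} $\Phi$ is a directed multigraph with the following data.
Each node $v$ has a vector space $X_v$ of \emph{labels} and a rational \emph{weight} $w_v$, which may be negative.
Each arc $e=(v,v')$ has an affine map $\pi_e:X_v\to X_{v'}$ and a rational \emph{penalty} $p_e\geq0$.
A \emph{selection} $S$ consists of a \emph{list} $S_v\subseteq X_v$ for each node, and its value is
\begin{equation}\label{eq: system}
\Phi(S)=\sum_v w_v|S_v|+\sum_{e=(v,v')}p_e\,|\pi_e(S_v)\setminus S_{v'}|.
\end{equation}
We call $|\pi_e(S_v)\setminus S_{v'}|$ the \emph{violation} of $e$.
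A nonnegative combination of expressions of the form~\eqref{eq: system} is again of this form, and we will define systems by writing down such combinations.
The \emph{size} $|\Phi|$ is the number of nodes plus the number of arcs.
The \emph{dimension} and the \emph{norm} of $\Phi$ are
\[
\dim\Phi=\max_v\dim X_v\qquad\text{and}\qquad\|\Phi\|=\sum_v|w_v|+\sum_e p_e.
\]

An \emph{assignment} is a selection in which every list has exactly one element, and $\val(\Phi)$ is the least value of an assignment.
A selection is \emph{$L$-small} if every list has at most $L$ elements; empty lists are allowed.
The system is \emph{$L$-sound} if $\Phi(S)\geq0$ for every $L$-small selection $S$.
We will map yes-instances to systems with $\val(\Phi)<0$ and no-instances to $L$-sound systems.
The network that we finally build has $O(|\Phi|\,\|\Phi\|\,2^{\dim\Phi})$ edges and a gap of about $L/|\Phi|$.
So our aim is to bring $\dim\Phi$ close to $\log L$, while the size and the norm remain bounded by a polynomial in $N$ that does not depend on $L$.

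\section{Lossless maps}\label{sec: lossless}

A family $(\rho_\tau)_{\tau\in T}$ of maps with a common domain is \emph{$(L,\eta)$-lossless} if
\[
\E_\tau|\rho_\tau(U)|\geq(1-\eta)|U|
\]
for every subset $U$ of the domain with $|U|\leq L$.
This property survives a restriction of the domain.
It also passes to the maps $(x,x')\mapsto(\rho_\tau(x),x')$, as one sees by treating each value of $x'$ separately.

Lossless maps enter our systems through a single gadget.
Let $v$ and $v_\tau$, for $\tau\in T$, be nodes, and let $\rho_\tau:X_v\to X_{v_\tau}$ be linear maps that form a $(2L,\eta)$-lossless family.
The \emph{link} from $v$ to the nodes $v_\tau$ is the expression
\[
\Lambda=\E_\tau\big[\,|S_{v_\tau}|+2|\rho_\tau(S_v)\setminus S_{v_\tau}|\,\big]-(1-2\eta)|S_v|.
\]
Its norm is at most 4.
Its value is $2\eta$ on any assignment that gives a label $x$ to $v$ and the label $\rho_\tau(x)$ to each $v_\tau$.
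The next lemma shows that on short lists a link measures inconsistency.
For a map $\rho:X\to X'$ and sets $U\subseteq X$ and $U'\subseteq X'$, define the \emph{discrepancy}
\[
\disc(\rho;U,U')=\sum_{y\in X'}\Big|\,|U\cap\rho^{-1}(y)|-[y\in U']\,\Big|.
\]
It vanishes exactly when $\rho$ maps $U$ bijectively onto $U'$, and it is at least $|U'\setminus\rho(U)|$.

\begin{lemma}\label{lem: link}
For every $L$-small selection, a link $\Lambda$ has the following properties.
\begin{enumerate}[(i)]
\item $\E_\tau\disc(\rho_\tau;S_v,S_{v_\tau})\leq\Lambda$. In particular, $\Lambda\geq0$.
\item If $U\subseteq X_v$ and $|U|\leq L$, then $|U\setminus S_v|\leq\E_\tau|\rho_\tau(U)\setminus S_{v_\tau}|+\Lambda+\eta|U|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Summing over the fibers of $\rho_\tau$ gives
\begin{align*}
\disc(\rho_\tau;S_v,S_{v_\tau})&=|S_v|+|S_{v_\tau}|-2|\rho_\tau(S_v)\cap S_{v_\tau}|\\
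&=|S_v|+|S_{v_\tau}|-2|\rho_\tau(S_v)|+2|\rho_\tau(S_v)\setminus S_{v_\tau}|.
\end{align*}
Now (i) follows from $\E_\tau|\rho_\tau(S_v)|\geq(1-\eta)|S_v|$.
For (ii), apply losslessness to $S_v\cup U$, which has at most $2L$ elements:
\[
(1-\eta)\big(|S_v|+|U\setminus S_v|\big)\leq\E_\tau\big[\,|S_{v_\tau}|+|\rho_\tau(S_v)\setminus S_{v_\tau}|+|\rho_\tau(U)\setminus S_{v_\tau}|\,\big].
\]
The right side is at most $\Lambda+(1-\eta)|S_v|+\E_\tau|\rho_\tau(U)\setminus S_{v_\tau}|$, and (ii) follows.
\end{proof}

We need two lossless families in which $|T|$ is much smaller than $L$.
Both come from the next lemma.
When $J$ is the identity matrix, the construction and its analysis are those of Guruswami, Umans, and Vadhan~\cite{guv}.
We repeat their argument to show that it tolerates a change of basis.

\begin{lemma}\label{lem: guv}
Let $h,q\geq2$ be powers of two, and let $K=\F_q[\xi]/(P)$, where $P$ is irreducible of degree $\nu$.
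Represent the elements of $K$ by polynomials of degree less than $\nu$.
Let $J\in K^{k\times k}$ be invertible, and for $f\in K$ put
\[
g_f=J^{-1}\big(f,f^h,\ldots,f^{h^{k-1}}\big)^{\top}\in K^k.
\]
Then the maps $\Gamma_\tau:K\to\F_q^k$ given by $\Gamma_\tau(f)=g_f(\tau)$, for $\tau\in\F_q$, are linear and form an $(h^k,2\nu hk/q)$-lossless family.
\end{lemma}
\begin{proof}
Linearity holds because $f\mapsto f^h$ is additive.
Let $D=q-2\nu hk$, which we may assume is positive.
Suppose that $U\subseteq K$ satisfies $|U|\leq h^k$ and $\sum_\tau|\Gamma_\tau(U)|<D|U|$.

Let $G_f=Jg_f\in\F_q[\xi]^k$, where the product is computed without reducing modulo $P$.
Its entries have degree less than $2\nu$ and are congruent to $f,f^h,\ldots,f^{h^{k-1}}$ modulo $P$.
Since $G_f(\tau)=J(\tau)\Gamma_\tau(f)$, there are fewer than $D|U|$ points $(\tau,G_f(\tau))$ with $\tau\in\F_q$ and $f\in U$.
By counting coefficients, these points are zeros of some nonzero polynomial
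\[
Q(\xi,y_0,\ldots,y_{k-1})=\sum_{j=0}^{|U|-1}Q_j(\xi)\,y_0^{j_0}\cdots y_{k-1}^{j_{k-1}},\qquad\deg Q_j<D,
\]
where $j_0,\ldots,j_{k-1}$ are the digits of $j$ in base $h$.
For $f\in U$, the polynomial $Q(\xi,G_f(\xi))$ has degree less than $D+2\nu hk=q$ and vanishes on $\F_q$, so it is zero.
This remains true when we divide $Q$ by the largest power of $P$ that divides every $Q_j$.
After this division, reduction modulo $P$ gives $\sum_jQ_jf^j=0$ in $K$ for every $f\in U$.
So a nonzero polynomial over $K$ of degree less than $|U|$ has $|U|$ roots, a contradiction.
\end{proof}

Irreducible polynomials in characteristic two can be found in deterministic polynomial time~\cite{shoup}, so these maps can be constructed efficiently.
Our first family is linear over a large field, which will keep its tensor powers small.

\begin{lemma}\label{lem: field family}
Given $d$, $L$, and $\eta$, one can construct a field $\F$ and $\F$-linear maps $A_\tau:\F^d\to\F^2$, for $\tau\in T$, such that the maps $A_\tau\otimes\mathrm{id}$ on $\F^d\otimes_\F X$ are $(2L,\eta)$-lossless for every $\F$-vector space $X$.
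The numbers $|T|$ and $\log|\F|$ and the running time are polynomial in $d$, $\log L$, and $1/\eta$.
\end{lemma}
\begin{proof}
In Lemma~\ref{lem: guv}, take $k=\lceil2\log(2L)\rceil$ and $\nu=kd$, let $h$ be the least power of two with $h\geq2k^2d/\eta$, and let $q=h^2$.
Then $2\nu hk/q\leq\eta$ and $h^k\geq4L^2$.
The field $K$ has a subfield $\F$ of order $h^k$, over which it has dimension $2d$.
Let $b_1,\ldots,b_k$ be a basis of $\F$ over $\F_h$, and let $J$ be the Moore matrix with entries $b_j^{h^i}$, for $0\leq i<k$ and $1\leq j\leq k$.
It is invertible because the $b_j$ are independent over $\F_h$.

For $\lambda\in\F$, let $M_\lambda\in\F_h^{k\times k}$ be the matrix of multiplication by $\lambda$ in this basis.
Raising the identities $\lambda b_j=\sum_l b_l(M_\lambda)_{lj}$ to the power $h^i$ gives
\[
\diag(\lambda,\lambda^h,\ldots,\lambda^{h^{k-1}})\,J=JM_\lambda,
\]
and hence $g_{\lambda f}=M_\lambda g_f$.
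The entries of $M_\lambda$ lie in $\F_h\subseteq\F_q$, so they are constant polynomials, and $\Gamma_\tau(\lambda f)=M_\lambda\Gamma_\tau(f)$.
The matrices $M_\lambda$ make $\F_q^k$ an $\F$-vector space, of dimension 2 because $q^k=|\F|^2$.
We have just shown that $\Gamma_\tau$ is $\F$-linear for this structure.
Let $A_\tau$ be its restriction to a fixed $d$-dimensional $\F$-subspace of $K$.
This family is $(2L,\eta)$-lossless.
The subfield and all bases can be found by linear algebra.

Now let $U\subseteq\F^d\otimes X$ with $|U|\leq2L$.
For a random $\F$-linear functional $\varphi$ on $X$, the map $\mathrm{id}\otimes\varphi$ sends a given nonzero tensor to zero with probability at most $1/|\F|$.
Since $\binom{2L}{2}<|\F|$, some $\mathrm{id}\otimes\varphi$ is injective on $U$.
The value $(A_\tau\otimes\mathrm{id})x$ determines $A_\tau((\mathrm{id}\otimes\varphi)x)$, so
\[
\E_\tau|(A_\tau\otimes\mathrm{id})(U)|\geq\E_\tau|A_\tau((\mathrm{id}\otimes\varphi)(U))|\geq(1-\eta)|U|.\qedhere
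\]
\end{proof}

The second family has nearly the shortest possible output, and it acts by translations.

\begin{lemma}\label{lem: additive family}
Given positive integers $r$ and $b$, as well as $L$ and $\eta$, one can construct vector spaces $Y$ and $Z$ and linear maps $A_\tau:Z\to Y$, for $\tau\in T$, such that the maps $(y,z)\mapsto y+A_\tau z$ on $Y\times Z$ are $(2L,\eta)$-lossless and
\[
\dim Z=b,\qquad|T|\leq\Big(\frac{b\log L}{\eta}\Big)^{O(r)},\qquad\dim Y\leq\Big(1+\frac1r\Big)\log(2L)+2\log|T|.
\]
The running time is polynomial in $L$ and $|T|$.
\end{lemma}
\begin{proof}
Let $\lambda=\lceil\log(2L)\rceil$, and let $\omega$ be the least power of two with $\omega\geq2\lambda(\lambda+b+1)/\eta$.
Apply Lemma~\ref{lem: guv} with $J$ the identity matrix and
\[
h=\omega^r,\qquad q=\omega^{r+1},\qquad k=\lceil\log(2L)/\log h\rceil,\qquad\nu=k+1+b.
\]
The maps $\Gamma_\tau$, for $\tau\in T=\F_q$, are then $(2L,\eta)$-lossless.
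The number $\ell=(k+1)\log q$ satisfies the bound claimed for $\dim Y$, and $\dim K\geq\ell+b$.

Consider the nonzero functionals on $K$ of the form $\varphi\circ\Gamma_\tau$, where $\varphi:\F_q^k\to\F_2$ is linear.
There are fewer than $q^{k+1}=2^\ell$ of them.
For any set of nonzero functionals, the method of conditional expectations finds a vector on which at least half of them are nonzero.
Repeating this at most $\ell$ times, we find a subspace $Y\subseteq K$ of dimension $\ell$ on which none of our functionals vanishes identically.
This means that $\Gamma_\tau(Y)=\Gamma_\tau(K)$ for every $\tau$.

Choose a subspace $Z\subseteq K$ of dimension $b$ with $Y\cap Z=\{0\}$, and linear maps $A_\tau:Z\to Y$ with $\Gamma_\tau(A_\tau z)=\Gamma_\tau(z)$.
Then $y+A_\tau z$ determines $\Gamma_\tau(y+A_\tau z)=\Gamma_\tau(y+z)$.
Since $(y,z)\mapsto y+z$ is injective, the new family inherits losslessness from $(\Gamma_\tau)$.
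\end{proof}

\section{A system for Max-Cut}\label{sec: maxcut}

The first system offers a reward for each selected hash value of a coloring of $H$.
To collect the reward without paying penalties, a selection must extend the hash value, for every vertex $i$, to a label that reveals the color of $i$.
It is then charged for the monochromatic edges.
We write the coloring as a tensor and perform the extension one factor at a time, so that no label has to hold the entire coloring.

\begin{lemma}\label{lem: maxcut system}
Given $H$ and $L\leq N^{\log N}$, one can construct in time $N^{O(1)}$ a system $\Phi$ with
\[
|\Phi|\leq N^{O(1)},\qquad\|\Phi\|=O(\sqrt{\log N}),\qquad\dim\Phi\leq2^{O(\sqrt{\log N})},
\]
where all implied constants are absolute.
If $H$ is a yes-instance then $\val(\Phi)\leq-\gamma$, and if $H$ is a no-instance then $\Phi$ is $L$-sound.
\end{lemma}
\begin{proof}
Let $a=\lceil\sqrt{\log N}\rceil$, $d=2^a$, and $\eta=\gamma/(8a)$.
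Since $d^a\geq N$, we can identify the vertices of $H$ with distinct tuples $i=(i_1,\ldots,i_a)\in\{1,\ldots,d\}^a$.
Take $\F$ and $(A_\tau)_{\tau\in T}$ from Lemma~\ref{lem: field family}, so that $|T|$ and $\log|\F|$ are at most $2^{O(a)}$.
For $1\leq l\leq d$, define $A^l_\tau:\F^d\to\F^3$ by $A^l_\tau x=(A_\tau x,x_l)$.
All tensor products below are over $\F$.

For each vertex $i$, each $0\leq j\leq a$, and each $\sigma\in T^a$, create a node $(i,j,\sigma)$.
Its label space is $(\F^3)^{\otimes j}\otimes(\F^2)^{\otimes(a-j)}$, the codomain of
\begin{equation}\label{eq: tensor}
A^{i_1}_{\sigma_1}\otimes\cdots\otimes A^{i_j}_{\sigma_j}\otimes A_{\sigma_{j+1}}\otimes\cdots\otimes A_{\sigma_a}.
\end{equation}
For $j=0$ this map does not depend on $i$, and we merge the nodes $(i,0,\sigma)$ into a single node $\sigma$.
Let $\pr_j$ be the projection that drops the third coordinate in the $j$th factor, and let $\pr=\pr_1\circ\cdots\circ\pr_a$.

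For each $i$, each $1\leq j\leq a$, and each choice of the coordinates of $\sigma$ other than $\sigma_j$, create a \emph{line node} with label space $(\F^3)^{\otimes(j-1)}\otimes\F^d\otimes(\F^2)^{\otimes(a-j)}$.
It has a link to the nodes $(i,j-1,\sigma)$, for $\sigma_j\in T$, whose maps apply $A_{\sigma_j}$ to the $j$th factor.
These maps are lossless by Lemma~\ref{lem: field family}.
For each $\sigma_j$, the line node also has an arc to $(i,j,\sigma)$ that applies $A^{i_j}_{\sigma_j}$ to the $j$th factor.
Add the link to the violation of this arc, average over $\sigma$, sum over $j$, and call the result $\Delta_i$.

Fix a linear map $\varphi:\F\to\F_2$ with $\varphi(1)=1$, and for $z\in(\F^3)^{\otimes a}$ put $\col(z)=\varphi(z_{3,\ldots,3})$.
Orient the edges of $H$ arbitrarily.
For each edge $ii'$ and each $\sigma$, create a node $(ii',\sigma)$ with label space $(\F^2)^{\otimes a}\times\F_2$.
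It receives arcs from $(i,a,\sigma)$ and from $(i',a,\sigma)$, with the respective maps
\[
\psi(z)=(\pr(z),\col(z))\qquad\text{and}\qquad\psi'(z)=(\pr(z),\col(z)+1).
\]
Let $\Xi_{ii',\sigma}$ be $|S_{(ii',\sigma)}|$ plus the violations of these two arcs.
The system is
\[
\Phi=\E_{ii'\in E(H)}\big[\E_\sigma\Xi_{ii',\sigma}+2\Delta_i+2\Delta_{i'}\big]-(1+\beta)\,\E_\sigma|S_\sigma|.
\]
Its size is $O(N^2a|T|^a)\leq N^{O(1)}$, its norm is at most $20a+5$, and its dimension is at most $3^ad\log|\F|\leq2^{O(a)}$.

Suppose that a coloring $\chi:V(H)\to\{0,1\}$ leaves at most an $\alpha$ fraction of the edges monochromatic.
View $\chi$, padded with zeros, as a tensor in $(\F^d)^{\otimes a}$.
Give $(i,j,\sigma)$ the image of $\chi$ under~\eqref{eq: tensor}.
Label the line nodes in the same way, with the identity in the $j$th factor.
Give $(ii',\sigma)$ the label $(y,\chi(i))$, where $y$ is the label of $\sigma$.
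Then $\Delta_i=2a\eta$ and $\Xi_{ii',\sigma}=1+[\chi(i)=\chi(i')]$, so $\val(\Phi)\leq\alpha-\beta+8a\eta=-\gamma$.

Now suppose that $H$ is a no-instance, and let $S$ be $L$-small.
Say that $y\in S_\sigma$ is \emph{lost at $i$} if $y\notin\pr(S_{(i,a,\sigma)})$.
Let $v$ be the line node between $(i,j-1,\sigma)$ and $(i,j,\sigma)$, and let $\rho$ and $\rho'$ be its maps to these two nodes.
Since $\rho=\pr_j\circ\rho'$,
\[
|S_{(i,j-1,\sigma)}\setminus\pr_j(S_{(i,j,\sigma)})|\leq|S_{(i,j-1,\sigma)}\setminus\rho(S_v)|+|\rho'(S_v)\setminus S_{(i,j,\sigma)}|.
\]
If we lift a lost label through the lists $S_{(i,1,\sigma)},S_{(i,2,\sigma)},\ldots$ for as long as possible, we stop at an element counted on the left for some $j$, and distinct labels have distinct lifts.
Summing over $j$ and using Lemma~\ref{lem: link}(i) therefore gives
\begin{equation}\label{eq: lost}
\E_\sigma|\{y\in S_\sigma\mid y\text{ is lost at }i\}|\leq\Delta_i.
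\end{equation}

Fix $\sigma$.
Each $y\in S_\sigma$ defines a coloring $\chi_y$ as follows.
If $y$ is lost at $i$ then $\chi_y(i)=0$, and otherwise $\chi_y(i)=\col(z)$ for some $z\in S_{(i,a,\sigma)}$ with $\pr(z)=y$.
The quantity $\Xi_{ii',\sigma}$ is at least the size of $\psi(S_{(i,a,\sigma)})\cup\psi'(S_{(i',a,\sigma)})$.
If $y$ is lost at neither $i$ nor $i'$, this union contains $(y,\chi_y(i))$ and $(y,\chi_y(i')+1)$, and these two pairs are distinct when $ii'$ is monochromatic.
Hence
\[
\Xi_{ii',\sigma}\geq\sum_{y\in S_\sigma}\Big(1+[\chi_y(i)=\chi_y(i')]-2[y\text{ is lost at }i]-2[y\text{ is lost at }i']\Big).
\]
Every $\chi_y$ leaves at least a $\beta$ fraction of the edges monochromatic.
Averaging over $ii'$ and $\sigma$ and applying~\eqref{eq: lost}, we get $\Phi(S)\geq0$.
\end{proof}

\section{Shortening the labels}\label{sec: shortening}

We now describe a transformation that shortens long labels by a constant factor and preserves soundness with the same $L$.
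A label is cut into $r$ blocks, and the blocks are hashed and added together.
Each new node stores such a sum and at most two blocks in the clear.
We first show that consistent lists at the new nodes come from a list of old labels, and then we simulate the arcs.

Fix an integer $r\geq4$ and linear maps $A_\tau:Z\to Y$, for $\tau\in T$, such that the maps $(y,z)\mapsto y+A_\tau z$ are $(2L,\eta)$-lossless.
Let $\Phi$ be a system with $\dim\Phi\leq r\dim Z$, and let $v$ be one of its nodes.
Write $X_v=Z_1\times\cdots\times Z_r$, where each $Z_j$ is identified with a subspace of $Z$ of dimension at most $\lceil\dim\Phi/r\rceil$.
An \emph{extended label} of $v$ is a vector $x=(x_0,x_1,\ldots,x_r)\in Y\times X_v$.

A \emph{face} is a tuple $F\in(T\cup\{*\})^r$ with at most two stars.
Faces with zero, one, and two stars are \emph{points}, \emph{lines}, and \emph{planes}, and the positions of the stars are the \emph{directions} of the face.
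Replacing one star by an element of $T$ gives a \emph{facet} of $F$.
For every face, create a node $(v,F)$ with label space $Y\times\prod_{j:F_j=*}Z_j$, and for an extended label $x$ define
\[
h_F(x)=\Big(x_0+\sum_{j:F_j\neq*}A_{F_j}x_j,\ (x_j)_{j:F_j=*}\Big).
\]
Suppose that $F'$ arises from $F$ by replacing the star in position $j$ by $\tau$.
The \emph{restriction} from $F$ to $F'$ is the map that adds $A_\tau x_j$ to the first component and forgets $x_j$.
It takes $h_F(x)$ to $h_{F'}(x)$, and restrictions in different directions commute.
As $\tau$ varies the restrictions form a $(2L,\eta)$-lossless family, so they define a link for each face $F$ and each of its directions $j$.
Absorbing the blocks one at a time, with independent $\sigma_1,\ldots,\sigma_r$, also shows that the family $(h_\sigma)_{\sigma\in T^r}$ is $(2L,r\eta)$-lossless.

For each set $I$ of one or two directions and each $j\in I$, average the link in direction $j$ over the faces whose set of directions is $I$.
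Let $\Theta_v$ be the sum of these $r^2$ averages, and let $\mu_v=\E_{\sigma\in T^r}|S_{(v,\sigma)}|$.

\begin{lemma}\label{lem: decoding}
There is an integer $C_0$, depending only on $r$, with the following property.
For every $L$-small selection on the nodes $(v,F)$ there is a random set $W$ of at most $L$ extended labels such that $\E|W|=\mu_v$ and
\[
\E\,\E_\sigma|h_\sigma(W)\setminus S_{(v,\sigma)}|\leq C_0\Theta_v,\qquad\E\,\E_\sigma|S_{(v,\sigma)}\setminus h_\sigma(W)|\leq C_0\Theta_v,
\]
where $\sigma\in T^r$ is independent of $W$.
\end{lemma}
\begin{proof}
We abbreviate $S_{(v,F)}$ to $S_F$.
If $F'$ is a facet of $F$, call $z\in S_F$ and $z'\in S_{F'}$ \emph{partners} when $z$ is the unique element of $S_F$ that restricts to $z'$.
For each pair $F,F'$, the partners form a matching.

For a point $\sigma$ and $y\in S_\sigma$, define an extended label $x=x(\sigma,y)$ as follows.
If $y$ has a partner on the line through $\sigma$ in direction $j$, let $x_j$ be the $Z_j$-component of that partner.
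Otherwise let $x_j=0$.
Then choose $x_0$ so that $h_\sigma(x)=y$.
We pick a uniformly random point $\sigma'$ and put
\[
W=\{x(\sigma',y)\mid y\in S_{\sigma'}\}.
\]
Thus $|W|=|S_{\sigma'}|\leq L$ and $\E|W|=\mu_v$.
Both remaining claims follow once we prove that
\begin{equation}\label{eq: overlap}
\E_{\sigma',\sigma}|h_\sigma(W)\cap S_\sigma|\geq\mu_v-C_0\Theta_v.
\end{equation}

Given $\sigma'$ and $\sigma$, consider the faces $F$ with $F_j\in\{\sigma'_j,\sigma_j,*\}$ for all $j$.
Here we treat $\sigma'_j$ and $\sigma_j$ as distinct symbols even if their values agree.
Form a graph on the disjoint union of the lists of these faces by joining partners.
Its maximum degree is at most $r+4$.
Call a vertex \emph{bad} if it is left unmatched by the matching of some face--facet pair, among these faces, that involves its list.

For one pair $F,F'$ with restriction $\rho$, at most $3\disc(\rho;S_F,S_{F'})$ elements are unmatched.
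Indeed, a fiber of size $k\neq1$ over an element of $S_{F'}$ accounts for $k+1\leq3|k-1|$ of them, and a fiber of size $k$ over any other label accounts for $k$.
There are at most $4\cdot3^r$ pairs.
In each of them the entries of $F'$ other than stars are independent and uniform, so the expected discrepancy is at most $\Theta_v$ by Lemma~\ref{lem: link}(i).
Hence the expected number of vertices within distance $2r$ of a bad vertex is at most $C_0\Theta_v$, where $C_0=12\cdot3^r(r+5)^{2r}$.

Let $y\in S_{\sigma'}$ have no bad vertex within distance $2r$.
For $0\leq i\leq r$, let $\sigma^i$ be the point that agrees with $\sigma$ in the first $i$ coordinates and with $\sigma'$ in the others.
Start from $y^0=y$ and follow partners along the lines that join consecutive points.
This gives labels $y^i\in S_{\sigma^i}$, where $y^{i-1}$ and $y^i$ have a common partner $z^i$ on a line in direction $i$.
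We claim that
\[
x(\sigma^{i-1},y^{i-1})=x(\sigma^i,y^i).
\]
Both sides take their $i$th block from $z^i$.
For $j\neq i$, let $z$ be the partner of $z^i$ on the plane with directions $i$ and $j$.
As $z$ is not bad, its restrictions to the lines in direction $j$ through $\sigma^{i-1}$ and $\sigma^i$ belong to the lists of those lines.
They restrict further to $y^{i-1}$ and $y^i$, because restrictions commute.
These two labels are not bad either, so the two restrictions of $z$ are their partners.
Both sides therefore take their $j$th block from $z$.
Finally, both sides are mapped to $z^i$ by $h_F$, where $F$ is the line of $z^i$, so their components in $Y$ agree too.
This proves the claim.

It follows that $h_\sigma(x(\sigma',y))=y^r\in S_\sigma$.
Distinct labels $y$ give distinct labels $y^r$, because every step follows a matching.
This proves~\eqref{eq: overlap}.
\end{proof}

Next we simulate an arc $e=(v,v')$.
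Extend its map to extended labels by $\hat\pi_e(x_0,x)=(x_0,\pi_e(x))$.
For each $\sigma'\in T^r$, since $\pi_e$ is affine, there are affine maps $f_j:Z_j\to Y$ such that
\[
h_{\sigma'}(\hat\pi_e(x))=x_0+f_1(x_1)+\cdots+f_r(x_r)
\]
for every extended label $x$ of $v$.
Here $h_{\sigma'}$ is the map belonging to $v'$.
We pass from $h_\sigma(x)$ to this value by exchanging one summand at a time.
For $\sigma\in T^r$ put
\begin{align*}
g_j(x)&=x_0+\sum_{1\leq i\leq j}f_i(x_i)+\sum_{i>j}A_{\sigma_i}x_i&&(0\leq j\leq r),\\
\bar g_j(x)&=\Big(x_0+\sum_{1\leq i<j}f_i(x_i)+\sum_{i>j}A_{\sigma_i}x_i,\ x_j\Big)&&(1\leq j\leq r).
\end{align*}
Both maps depend only on $e$, $\sigma'$, and $\sigma_{j+1},\ldots,\sigma_r$.
For each choice of these data there is a node $P_j$ with label space $Y$ and, if $j\geq1$, a node $\bar P_j$ with label space $Y\times Z_j$.
All of these nodes are new, except that $P_0=(v,\sigma)$ and $P_r=(v',\sigma')$.

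The node $\bar P_j$ has a link to the nodes $P_{j-1}$, for $\sigma_j\in T$, with the maps $(y,z)\mapsto y+A_{\sigma_j}z$.
It also has an arc to $P_j$ with the map $(y,z)\mapsto y+f_j(z)$.
These maps take $\bar g_j(x)$ to $g_{j-1}(x)$ and to $g_j(x)$, respectively.
Add the link to the violation of this arc, average over $\sigma$ and $\sigma'$, sum over $j$, and call the result $\Psi_e$.
The transformed system is
\[
\Phi'=\sum_vw_v\mu_v+\sum_{e=(v,v')}p_e\Big(\Psi_e+C_0(\Theta_v+\Theta_{v'})+2r\eta(\mu_v+\mu_{v'})\Big).
\]

\begin{lemma}\label{lem: shortening}
There is an integer $C$, depending only on $r$, such that
\begin{align*}
\dim\Phi'&\leq\dim Y+2\lceil\dim\Phi/r\rceil,&|\Phi'|&\leq C|T|^{2r}|\Phi|,\\
\val(\Phi')&\leq\val(\Phi)+C\eta\|\Phi\|,&\|\Phi'\|&\leq C\|\Phi\|.
\end{align*}
If $\Phi$ is $L$-sound, then so is $\Phi'$.
\end{lemma}
\begin{proof}
The bounds on the dimension and the size can be read off the construction.
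The bound on the norm holds because $\mu_v$, $\Theta_v$, and $\Psi_e$ have norms at most $1$, $4r^2$, and $5r$.

Take an assignment $(x^v)_v$ for $\Phi$ and let $\hat x^v=(0,x^v)$.
Give $(v,F)$ the label $h_F(\hat x^v)$.
For each arc $e=(v,v')$, give the new nodes $P_j$ and $\bar P_j$ the labels $g_j(\hat x^v)$ and $\bar g_j(\hat x^v)$.
Every link then has value $2\eta$.
Only the arcs from $\bar P_r$ to $P_r$ can be violated, and only if $\pi_e(x^v)\neq x^{v'}$.
So $\mu_v=1$, $\Theta_v=2r^2\eta$, and $\Psi_e\leq2r\eta+[\pi_e(x^v)\neq x^{v'}]$.
This gives the bound on $\val(\Phi')$.

Now assume that $\Phi$ is $L$-sound, and let $S$ be an $L$-small selection for $\Phi'$.
For each node $v$ of $\Phi$, draw a set $W_v$ as in Lemma~\ref{lem: decoding}.
Fix these sets for the moment, and consider an arc $e=(v,v')$.
Lemma~\ref{lem: link}(ii), applied to the set $\bar g_j(W_v)$, which does not depend on $\sigma_j$, gives
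\[
|\bar g_j(W_v)\setminus S_{\bar P_j}|\leq\E_{\sigma_j}|g_{j-1}(W_v)\setminus S_{P_{j-1}}|+\Lambda+\eta|W_v|,
\]
where $\Lambda$ is the link of $\bar P_j$.
Moreover, $|g_j(W_v)\setminus S_{P_j}|$ is at most $|\bar g_j(W_v)\setminus S_{\bar P_j}|$ plus the violation of the arc from $\bar P_j$ to $P_j$.
Averaging these inequalities and chaining them over $j$, we obtain
\begin{equation}\label{eq: chain}
\E_{\sigma'}|h_{\sigma'}(\hat\pi_e(W_v))\setminus S_{(v',\sigma')}|\leq\E_\sigma|h_\sigma(W_v)\setminus S_{(v,\sigma)}|+\Psi_e+r\eta|W_v|.
\end{equation}
The set $U=\hat\pi_e(W_v)\cup W_{v'}$ has at most $2L$ elements, so
\begin{align*}
(1-r\eta)|U|&\leq\E_{\sigma'}|h_{\sigma'}(U)|\\
&\leq|W_{v'}|+\E_{\sigma'}|S_{(v',\sigma')}\setminus h_{\sigma'}(W_{v'})|+\E_{\sigma'}|h_{\sigma'}(\hat\pi_e(W_v))\setminus S_{(v',\sigma')}|.
\end{align*}
Here $|U|-|W_{v'}|=|\hat\pi_e(W_v)\setminus W_{v'}|$ and $|U|\leq|W_v|+|W_{v'}|$.
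Substitute~\eqref{eq: chain} and take the expectation over the random sets.
By Lemma~\ref{lem: decoding},
\[
\E|\hat\pi_e(W_v)\setminus W_{v'}|\leq\Psi_e+C_0(\Theta_v+\Theta_{v'})+2r\eta(\mu_v+\mu_{v'}).
\]
Since $\E|W_v|=\mu_v$ holds with equality, the signs of the weights do not matter, and
\begin{equation}\label{eq: soundness}
\Phi'(S)\geq\E\Big[\sum_vw_v|W_v|+\sum_{e=(v,v')}p_e|\hat\pi_e(W_v)\setminus W_{v'}|\Big].
\end{equation}
For $y\in Y$, the lists $S^y_v=\{x\in X_v\mid(y,x)\in W_v\}$ form an $L$-small selection $S^y$ for $\Phi$.
The maps $\hat\pi_e$ preserve the component in $Y$, so the expression in brackets in~\eqref{eq: soundness} equals $\sum_{y\in Y}\Phi(S^y)$.
This is nonnegative, and hence $\Phi'(S)\geq0$.
\end{proof}

\section{Hardness of approximation}\label{sec: hardness}

We apply Lemma~\ref{lem: shortening} repeatedly to the system of Lemma~\ref{lem: maxcut system}.
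Only $O(\sqrt{\log N})$ rounds are needed, and each of them multiplies the size by $2^{O(\sqrt{\log N})}$.
The size therefore stays polynomial in $N$.

\begin{proposition}\label{prop: short system}
For every $\theta>1$ there is a constant $\kappa$ such that the following holds for all sufficiently large $N$.
Given $H$ and $L\leq N^{\log N}$, one can construct, in time polynomial in $N$ and $L$, a system $\Phi$ with integer weights and penalties such that
\[
|\Phi|\leq N^\kappa,\qquad\|\Phi\|\leq N^\kappa,\qquad2^{\dim\Phi}\leq NL^\theta.
\]
If $H$ is a yes-instance then $\val(\Phi)<0$, and if $H$ is a no-instance then $\Phi$ is $L$-sound.
\end{proposition}
\begin{proof}
Choose $r\geq4$ with $\frac{r+1}{r-2}\leq\theta$, and let $C$ be the constant of Lemma~\ref{lem: shortening}.
Implied constants in this proof depend only on $r$.
Let $\Phi_0$ be the system of Lemma~\ref{lem: maxcut system}, and put
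\[
b=\max\{\dim\Phi_0,\lceil\log^3N\rceil\},\qquad k=\lceil\log b\rceil,\qquad\eta=\frac{\gamma}{2kC^k\lceil\|\Phi_0\|\rceil}.
\]
Then $k=O(\sqrt{\log N})$, and $b$ and $1/\eta$ are at most $2^{O(\sqrt{\log N})}$.
Lemma~\ref{lem: additive family} supplies maps $A_\tau:Z\to Y$ with $\dim Z=b$ and
\[
|T|\leq2^{O(\sqrt{\log N})},\qquad\dim Y\leq\Big(1+\frac1r\Big)\log L+O(\sqrt{\log N}).
\]
Using these maps, let $\Phi_{i+1}=\Phi_i'$ for $0\leq i<k$.
By induction,
\[
\dim\Phi_i\leq\Big(\frac2r\Big)^ib+\frac{r}{r-2}(\dim Y+2).
\]
Since $\dim Y=O(\log^2N)$, this is at most $rb$ for large $N$, so the transformation is applicable in every round.
At the end we have $\dim\Phi_k\leq\theta\log L+O(\sqrt{\log N})$, as well as
\[
|\Phi_k|\leq(C|T|^{2r})^k|\Phi_0|\leq N^{O(1)}\qquad\text{and}\qquad\|\Phi_k\|\leq C^k\|\Phi_0\|\leq N^{O(1)}.
\]
For a no-instance, $\Phi_k$ is $L$-sound.
For a yes-instance, $\val(\Phi_k)\leq-\gamma+k\eta C^k\|\Phi_0\|\leq-\gamma/2$.
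Each round multiplies a common denominator of the coefficients by at most $2^{O(\sqrt{\log N})}$, so the computation takes polynomial time.

To obtain $\Phi$, multiply all weights and penalties of $\Phi_k$ by $2(|\Phi_k|+1)/\gamma$ and round them up to integers.
Rounding up does not decrease the value of any selection, so soundness is preserved.
It increases the value of an assignment by at most $|\Phi_k|$, so $\val(\Phi)\leq-1$ for a yes-instance.
\end{proof}

It remains to turn a system into a network.
The value~\eqref{eq: system} can be written as a directed cut function plus a linear term, and it is classical that such a function is an undirected \st-cut function up to scaling and an additive constant (see~\cite{picard}).
A related passage from directed to undirected graphs is used in~\cite{gss}.

\begin{lemma}\label{lem: network}
Let $\Phi$ be a nonzero system with integer weights and penalties, and let $Q=4\|\Phi\|$.
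Given $L$, one can construct an \nfi{} instance on a simple bipartite graph, with unit costs, capacities in $\{1,QL\}$, budget $B\leq m$, and $n+m=O(|\Phi|\,\|\Phi\|\,2^{\dim\Phi})$, such that
\begin{enumerate}[(i)]
\item if $\val(\Phi)<0$, then $\OPT\leq Q|\Phi|$, and
\item if $\Phi$ is $L$-sound, then $\OPT\geq QL/2$.
\end{enumerate}
The running time is polynomial in $|\Phi|$, $\|\Phi\|$, $2^{\dim\Phi}$, and $\log L$.
\end{lemma}
\begin{proof}
We start with a directed multigraph $D$.
It has a \emph{label vertex} $(v,x)$ of weight $w_v$ for each node $v$ and each $x\in X_v$.
It also has a vertex $(e,y)$ of weight 0 for each arc $e=(v,v')$ and each $y\in X_{v'}$.
For each such $e$, there are $p_e$ parallel arcs from every $(v,x)$ to $(e,\pi_e(x))$, and $p_e$ parallel arcs from every $(e,y)$ to $(v',y)$.

For $U\subseteq V(D)$, let $F(U)$ be the total weight of $U$ plus the number of arcs that leave $U$.
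The label vertices in $U$ form a selection $S$.
For every $y\in\pi_e(S_v)\setminus S_{v'}$, at least $p_e$ arcs incident with $(e,y)$ leave $U$.
Hence $F(U)\geq\Phi(S)$.
Equality holds if $U$ contains $(e,y)$ exactly when $y\in\pi_e(S_v)$.

For $z\in V(D)$, let $\ex(z)$ be its outdegree minus its indegree plus twice its weight.
Build a multigraph on $V(D)\cup\{s,t\}$ with the following \emph{heavy} edges, each of capacity $QL$:
the arcs of $D$ without their directions, $\ex(z)$ edges $zt$ whenever $\ex(z)>0$, $-\ex(z)$ edges $sz$ whenever $\ex(z)<0$, and one edge $st$.
In addition, join each label vertex to $t$ by $Q$ \emph{light} edges of capacity 1.
All costs are 1, and the budget is $B=\sum_z\max\{0,-\ex(z)\}$.
The number of heavy edges in $\delta(U\cup\{s\})$ is
\begin{equation}\label{eq: heavy}
B+1+|\delta_D(U)|+\sum_{z\in U}\ex(z)=B+1+2F(U),
\end{equation}
where $\delta_D(U)$ contains the arcs of both directions.
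The number of light edges in this cut is $Q|S|$, where $|S|=\sum_v|S_v|$.

If $\val(\Phi)<0$, some set $U$ with one label vertex per node has $F(U)\leq-1$.
By~\eqref{eq: heavy} we can afford to remove all heavy edges of its cut, which leaves capacity at most $Q|\Phi|$.

Suppose instead that $\Phi$ is $L$-sound, and consider any cut $U\cup\{s\}$ and any set $R$ of at most $B$ edges.
If some heavy edge of the cut is not in $R$, the remaining capacity is at least $QL$.
Otherwise~\eqref{eq: heavy} gives $\Phi(S)\leq F(U)<0$, and so $|S|>L$.
In this case the number of light edges in $R$ is less than
\[
-2F(U)\leq-2\Phi(S)\leq2\|\Phi\|\,|S|=Q|S|/2,
\]
and the remaining capacity is at least $Q|S|/2\geq QL/2$.
By~\eqref{eq: opt} this proves (ii).

Finally, replace every edge by a path of two edges with the same cost and capacity.
Removing either of them has the same effect on the flow as removing the original edge, so $\OPT$ does not change, and the graph becomes simple and bipartite.
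The bound on $n+m$ holds because $D$ has at most $|\Phi|2^{\dim\Phi}$ vertices and at most $2\|\Phi\|2^{\dim\Phi}$ arcs.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm: hardness}
For every $\epsilon\in(0,1)$, it is NP-hard to approximate \nfi{} within a factor of $(n+m)^{1-\epsilon}$.
This holds even for simple bipartite graphs with unit costs and two distinct, polynomially bounded capacities.
\end{theorem}
\begin{proof}
Let $\theta=1+\epsilon$, and let $\kappa$ be the constant of Proposition~\ref{prop: short system}.
Put $L=N^j$, where $j$ is a fixed integer with $\epsilon^2j>3\kappa+3$.
For large $N$ we have $L\leq N^{\log N}$.
Proposition~\ref{prop: short system} and Lemma~\ref{lem: network} turn a graph $H$ from Fact~\ref{fact: maxcut}, in deterministic polynomial time, into an \nfi{} instance with $n+m\leq N^{2\kappa+2}L^{1+\epsilon}$.
Its optimal value is at most $Q|\Phi|$ if $H$ is a yes-instance and at least $QL/2$ if $H$ is a no-instance.
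The ratio of these two bounds is
\[
\frac{L}{2|\Phi|}\geq\frac{L}{N^{\kappa+1}}>N^{2\kappa+2}L^{1-\epsilon^2}\geq(n+m)^{1-\epsilon}.
\]
An $(n+m)^{1-\epsilon}$-approximation algorithm would therefore tell the two cases apart.
\end{proof}

Since $B+1\leq n+m$ in these instances, the algorithms of~\cite{cz} and~\cite{bt} both have the best possible exponent.

\begin{corollary}
Unless P${}={}$NP, there is no $\epsilon>0$ for which \nfi{} with unit costs has an $n^{1-\epsilon}$-approximation or a $(B+1)^{1-\epsilon}$-approximation.
\end{corollary}

\section{Variants of \nfi{}}\label{sec: variants}

The construction applies to several neighboring problems.
In \emph{Budgeted Minimum \st-Cut} (\bmc{}) one seeks an \st-cut of least capacity among those of cost at most $B$.
In \emph{Minimum-Size Bounded-Capacity Cut}~\cite{hkps} one seeks an \st-cut of capacity at most $B$ with as few vertices as possible on the side of $s$.
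In \emph{min-cost \nfi{}} one seeks a cheapest set of edges whose removal brings the maximum flow down to at most $B$.
Its special case with unit capacities is \emph{$k$-Route \st-Cut}, where $k=B+1$.
Finally, \emph{directed \nfi{}} is posed on a digraph, and in \emph{node-wise \nfi{}} one removes vertices instead of edges.

\begin{corollary}\label{cor: variants}
For every $\epsilon\in(0,1)$, each of the following problems is NP-hard to approximate within a factor of $n^{1-\epsilon}$: \bmc{}, Minimum-Size Bounded-Capacity Cut, $k$-Route \st-Cut, and the min-cost, directed, and node-wise variants of \nfi{}.
For $k$-Route \st-Cut, where $k$ is part of the input, the factor $k^{1-\epsilon}$ is NP-hard as well.
\end{corollary}
\begin{proof}
Use the parameters from the proof of Theorem~\ref{thm: hardness}.
For the first two problems, take the multigraph of Lemma~\ref{lem: network} before its edges are subdivided.
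By~\eqref{eq: heavy}, the cut $U\cup\{s\}$ has at most $B$ heavy edges exactly when $F(U)<0$.
For a yes-instance there is such a set with $|U|\leq|\Phi|$.
For a no-instance every such set contains more than $L$ label vertices.
To obtain an instance of \bmc{}, give the heavy edges cost 1 and capacity 0, and give the light edges cost 0 and capacity 1.
To obtain an instance of Minimum-Size Bounded-Capacity Cut, give the heavy edges capacity 1 and delete the light edges.
In both cases the gap is at least $L/(2|\Phi|)$.

For the other problems, start from the instance of Theorem~\ref{thm: hardness}.
Regard its capacities as removal costs and put $k=B+1$.
By Menger's theorem, the optimal value of this $k$-Route \st-Cut instance is again given by~\eqref{eq: opt}, as observed in~\cite{ls}.
This also covers min-cost \nfi{}.
As in~\cite{cz}, the directed variant is obtained by replacing each edge by two opposite arcs, and the node-wise variant by placing a vertex of cost 1 on each edge and giving all other vertices cost $B+1$.
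Neither change affects the optimal value, and the new graphs have at most $n+m$ vertices.
\end{proof}

Chestnut and Zenklusen~\cite{cz} also give a $2(n-1)$-approximation for \bmc{}, so the exponent in Corollary~\ref{cor: variants} is optimal for that problem.
Our results do not address factors of lower order.
For example, they leave open whether \nfi{} has an $O(n/\log n)$-approximation.

\end{document}
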